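\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\CS}{\mathrm{CS}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\F}{\mathfrak F}

\begin{document}
\title{\bf The $SU(n)$ invariants and the volume of highly twisted arborescent knots}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the $SU(n)$ Volume Conjecture of Chen-Liu-Zhu at the roots $q=e^{\pi\ii/(N+a)}$, for every $n$ and for all arborescent knots whose weights are even and sufficiently large. To our knowledge, for $n\geqslant3$ it was known only for the figure-eight knot. We find the leading term for every complex $a$, which explains the range of $a$ in the conjecture. For the two-bridge knots in this family we also treat the colors given by rectangular Young diagrams with $k$ rows, and prove that the growth rate is $k$ times the hyperbolic volume.
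\end{abstract}

\section{Introduction}

Let $n\geqslant 2$ and $1\leqslant k\leqslant n/2$. We normalize $q$ so that the vector representation of $U_q(\mathfrak{sl}_n)$ has quantum dimension $(q^n-q^{-n})/(q-q^{-1})$.

\begin{definition}
For a knot $K$, let $J_N^{n,k}(K;q)$ be the Reshetikhin-Turaev invariant of $K$ with the zero framing, colored by the irreducible $U_q(\mathfrak{sl}_n)$-module whose Young diagram $(N^k)$ has $k$ rows of length $N$, and normalized to be $1$ on the unknot.
\end{definition}

This is a Laurent polynomial in $q$ \cite{Le}. For $k=1$ the color is the $N$-th symmetric power, and $J_N^{2,1}$ is the colored Jones polynomial of dimension $N+1$. Chen, Liu and Zhu proposed the following extension to higher rank of the Volume Conjecture of Kashaev \cite{Ka} and Murakami-Murakami \cite{MM}.

\begin{conjecture}[\cite{CLZ}]\label{VC}
Let $K$ be a hyperbolic knot and let $a\in\{1,\dots,n-1\}$. Then
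$$\lim_{N\to\infty}\frac{2\pi}{N}\log J^{n,1}_N\big(K;e^{\frac{\pi\ii}{N+a}}\big)=\Vol(S^3\smallsetminus K)+\ii\,\CS(S^3\smallsetminus K).$$
\end{conjecture}

They also predicted that there is no exponential growth for the other integers $a$, and they proved both statements for the figure-eight knot. Wong and Au \cite{WA} refined the asymptotics for that knot. For $n=2$ more is known: see \cite{O,OY,O7} for knots with at most seven crossings, \cite{CZ} for twist knots and \cite{Mu} for double twist knots. For $n\geqslant3$ we know of no other hyperbolic knot for which Conjecture \ref{VC} has been proved.

We consider the following knots. A \emph{band tangle} is an oriented framed tangle in a square, with two ends at the top and two at the bottom, which point in and out alternately around the square. Such tangles are multiplied by stacking. Let $\F$ be the rotation by a quarter turn. Let $\Theta$ be the full twist of the band bounded by two vertical strands, including the curl that it gives to each strand. Let $T$ be a rooted planar tree with $m\geqslant2$ vertices, and let $\mathbf b=(b_v)$ assign an integer to each vertex. If $v$ has children $w_1,\dots,w_p$, we put
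\begin{equation}\label{tangle}
A_v=\Theta^{b_v}\,\F(A_{w_1})\cdots\F(A_{w_p}),
\end{equation}
where the two possible orientations of the ends alternate with the depth of $v$. Joining the top of the tangle of the root to its bottom gives the arborescent link $K(T,\mathbf b)$ with weights $2b_v$. Its diagram has writhe zero. It is a knot exactly when $T$ has a perfect matching, and then $m$ is even. When $T$ is a path, it is the two-bridge link with the continued fraction $2b_1-1/(2b_2-1/(\cdots-1/2b_m))$.

Our main result is the following.

\begin{theorem}\label{main}
Suppose that $T$ has a perfect matching. There is a $B>0$, depending only on $T$, such that the following holds if all $|b_v|\geqslant B$. The knot $K=K(T,\mathbf b)$ is hyperbolic, and there is a $\zeta\in\mathbb C$ with
$$\re\zeta=\Vol(S^3\smallsetminus K),\qquad \im\zeta\equiv\CS(S^3\smallsetminus K)\pmod{\pi^2/2},$$
and for each $n\geqslant2$ there is an $\omega_n\neq0$, such that with $r=N+a$,
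$$\lim_{N\to\infty} r^{\frac52-2n}\,e^{-\frac{r\zeta}{2\pi}}\,J_N^{n,1}\big(K;e^{\frac{\pi\ii}{r}}\big)=\frac{\omega_n}{\Gamma(a)\Gamma(n-a)}$$
locally uniformly in $a\in\mathbb C$.
\end{theorem}

The integers at which the right hand side is nonzero are exactly $a=1,\dots,n-1$. Hence we have

\begin{corollary}
Conjecture \ref{VC}, with the Chern-Simons invariant taken modulo $\pi^2/2$, is true for these knots for all $n\geqslant 2$ and all $a\in\{1,\dots,n-1\}$.
\end{corollary}

The volumes of these knots tend to $2(m-1)v_8$ as all $|b_v|\to\infty$, where $v_8$ is the volume of the regular ideal octahedron. So the family has unbounded volume. For colors with several rows a new growth rate appears.

\begin{theorem}\label{main2}
In Theorem \ref{main}, suppose that $T$ is a path. Then for $1\leqslant k\leqslant n/2$ there is an $\omega_{n,k}\neq0$ such that
$$\lim_{N\to\infty} r^{\frac{5k^2}2-2kn}\,e^{-\frac{kr\zeta}{2\pi}}\,J_N^{n,k}\big(K;e^{\frac{\pi\ii}{r}}\big)=\frac{\omega_{n,k}}{\prod_{i=0}^{k-1}\Gamma(a-i)\Gamma(n-a-i)}$$
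locally uniformly in $a\in\mathbb C$. In particular, if $a\in\{k,\dots,n-k\}$ or $a\notin\mathbb Z$, then
$$\lim_{N\to\infty}\frac{2\pi}{N}\log\Big|J_N^{n,k}\big(K;e^{\frac{\pi\ii}{N+a}}\big)\Big|=k\,\Vol(S^3\smallsetminus K).$$
\end{theorem}

The value $a=\frac12$ gives the root $e^{2\pi\ii/(2N+1)}$ used by Chen and Yang \cite{CY}. We do not prove Conjecture \ref{VC} for all hyperbolic knots, and the constant $B$ is not explicit. Nor do we treat the roots $e^{s\pi\ii/(N+a)}$ with $s>1$, which are also considered in \cite{CLZ}.

\medskip
\noindent\textbf{Outline of the proofs.}
The strategy is the one that Yang \cite{Y} used for the relative Turaev-Viro invariants with small cone angles, which builds on Ohtsuki's method \cite{O}. The summand of a state sum is largest at the regular ideal octahedron, and its exponent is concave there. Each Fourier coefficient prescribes a holonomy. If the holonomy is small, the saddle point stays in the region of concavity, and the critical value is identified through the edge lengths of hyperideal tetrahedra. In our setting it is the large twisting that makes the holonomy small.

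In Proposition \ref{racah} we compute the action of $\F$, and in Propositions \ref{tree} and \ref{det} we obtain a state sum and a determinant formula. The terms of the state sum have poles at integers $a$, so we work with $2a\notin\mathbb Z$ and finish with the maximum principle. The summand is odd in each vertex variable. This kills the zeroth Fourier coefficient and produces the factor $\sin\pi a$ that cancels the poles (Proposition \ref{Poisson}). Cancellations of this type were pointed out by Chen-Murakami \cite{CM}, and are central to \cite{Mu} and to the work of Shen \cite{Sh} on Dehn fillings of fundamental shadow links; see also \cite{MWYY}. We identify the critical value in Section \ref{cv}, estimate the leading term and the remaining terms in Sections \ref{leading} and \ref{other}, and prove the theorems in Section \ref{pf}.

\section{Relationship with the $q$-Racah polynomials}

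The matrix of $\F$ is known in the physics literature as a Racah matrix. See \cite{NRZ} for symmetric colors, \cite{Mo} for rectangular colors and \cite{MMMRS} for its use on arborescent knots. We give a proof of the formula we need. It follows the classical description of spherical functions as orthogonal polynomials, and the determinant in it is an analogue of the formula of Berezin-Karpelevich \cite{BK}.

Let $s(u)=-\ii\,(q^u-q^{-u})$. To a pair $(N,n)$ we attach $h=\frac{n-1}2$ and, for $0\leqslant l\leqslant N$,
$$X_l=q^{2(l+h)}+q^{-2(l+h)},\qquad \theta_l=q^{2l(l+2h)},\qquad d_l=\frac{s(2l+2h)}{s(2h)}\prod_{i=1}^{n-2}\frac{s(l+i)^2}{s(i)^2},$$
$$D=\prod_{i=1}^{n-1}\frac{s(N+i)}{s(i)},\qquad Z_j=\prod_{i=0}^{j-1}s(i+1)s(i+n-1)s(i-N)s(i+N+n),$$
\begin{equation}\label{phi}
\varphi(l,l')=\sum_{j=0}^N\frac1{Z_j}\prod_{i=0}^{j-1}(X_l-X_i)(X_{l'}-X_i).
\end{equation}
We have $X_l-X_i=s(i-l)s(i+l+2h)$. So with $Q=q^2$,
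$$\varphi(l,l')={}_4\phi_3\big(Q^{-l},Q^{l+n-1},Q^{-l'},Q^{l'+n-1};\,Q^{-N},Q^{N+n},Q^{n-1};\,Q,Q\big).$$
This is the $q$-Racah polynomial with base $Q$ and parameters $(Q^{-N-1},Q^{N+n-1},Q^{n-2},1)$. For these parameters the weight of \cite[Section 14.2]{KLS} reduces to $d_l$. Therefore the functions $\varphi(j,\cdot)$, $0\leqslant j\leqslant N$, are orthogonal for the weight $d_l$. By (\ref{phi}), $\varphi(j,l)=\varphi(l,j)$ is a polynomial of degree $j$ in $X_l$ with the leading coefficient $c_j=Z_j^{-1}\prod_{i<j}(X_j-X_i)$.

Let $R$ be the module with diagram $(N^k)$ and let $D_R$ be its quantum dimension. For the rest of this section the quantities above are those attached to
$$(N',n')=(N+k-1,\ n-2k+2).$$
By the Littlewood-Richardson rule, $R\otimes R^*\cong R^*\otimes R$ is the sum, without multiplicities, of the modules $W_\mu$ with highest weights $(\mu_1,\dots,\mu_k,0,\dots,0,-\mu_k,\dots,-\mu_1)$, where $\mu\subset(N^k)$. Let $P_\mu$ be the projection to $W_\mu$. A band tangle colored by $R$ acts as a linear combination of the $P_\mu$. Put
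$$l_i=\mu_i+k-i,\qquad \Delta(\mu)=\prod_{i<j}(X_{l_i}-X_{l_j}),\qquad d_*=\prod_{j=0}^{k-1}d_j,\quad \theta_*=\prod_{j=0}^{k-1}\theta_j,\quad Z_*=\prod_{j=0}^{k-1}Z_j.$$
By Weyl's formula and the formula for the ribbon element, the quantum dimension of $W_\mu$ and the eigenvalue of $\Theta$ on it are
\begin{equation}\label{dim}
d_\mu=\frac{\Delta(\mu)^2}{\Delta(\emptyset)^2\,d_*}\prod_{i=1}^kd_{l_i},\qquad \theta_\mu=\theta_*^{-1}\prod_{i=1}^k\theta_{l_i}.
\end{equation}

\begin{proposition}\label{racah}
For either orientation of the ends, and with $l'_i=\nu_i+k-i$,
$$\F^{\pm1}(P_\mu)=\frac{d_\mu}{D_R}\sum_\nu\varphi_R(\mu,\nu)P_\nu,\qquad\text{where}\quad \varphi_R(\mu,\nu)=Z_*\frac{\det\big[\varphi(l_i,l'_j)\big]}{\Delta(\mu)\Delta(\nu)}.$$
\end{proposition}

\begin{proof}
Both sides are rational in $q$, so we may take $q>1$. We identify $\sum_\nu f(\nu)P_\nu$ with the function $f$. The pairing $\mathrm{tr}_q(fg)=\sum_\nu d_\nu f(\nu)g(\nu)$ is then positive definite on real functions. An isotopy of the closed diagram in the sphere gives
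\begin{equation}\label{orth}
\mathrm{tr}_q\big(\F(P_\lambda)\,\F^{-1}(P_\mu)\big)=\mathrm{tr}_q(P_\lambda P_\mu)=\delta_{\lambda\mu}d_\mu.
\end{equation}
Write $\mu\preceq\lambda$ if $\mu_1+\dots+\mu_i\leqslant\lambda_1+\dots+\lambda_i$ for all $i$. For $\lambda\subset(N^k)$, let $\mathcal P_\lambda$ be the span of the Schur polynomials $s_\mu(X_{l'_1},\dots,X_{l'_k})$ with $\mu\preceq\lambda$, viewed as functions of $\nu$. They are linearly independent, because $X_0,\dots,X_{N'}$ are distinct.

For $j\leqslant k$, let $E_j$ be a circle around the two strands, colored by the $j$-th exterior power $\Lambda^j$ of the vector representation. Its eigenvalue on $W_\nu$ is the $j$-th elementary symmetric function of the $2k$ numbers $q^{\pm(2l'_i+n'-1)}$ and of $n-2k$ constants. This is $e_j(X_{l'_1},\dots,X_{l'_k})$ plus a linear combination of the $e_i$ with $i<j$. Hence $\mathcal P_\lambda$ is spanned by the products $E_{j_1}\cdots E_{j_p}$ for which the diagram with columns $j_1,\dots,j_p$ is $\preceq\lambda$.

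After a quarter turn of such a product, a horizontal line through the middle meets only the circles. So the rotated tangle factors through $\bigotimes_i\Lambda^{j_i}\otimes(\Lambda^{j_i})^*$, which contains $W_\mu$ only if $\mu\preceq\lambda$. Comparing dimensions, we get
$$\mathcal P_\lambda=\mathrm{span}\{\F(P_\mu):\mu\preceq\lambda\}=\mathrm{span}\{\F^{-1}(P_\mu):\mu\preceq\lambda\}.$$
By (\ref{orth}), $\F^{\pm1}(P_\lambda)$ is an element of $\mathcal P_\lambda$ that is orthogonal to all $\mathcal P_\mu$ with $\mu\prec\lambda$. This determines it up to a scalar.

The function $\varphi_R(\lambda,\cdot)$ is a nonzero multiple of $s_\lambda$ plus a combination of the $s_\mu$ with $\mu\subsetneq\lambda$. By (\ref{dim}) and the Cauchy-Binet formula, these functions are mutually orthogonal. So $\F^{\pm1}(P_\lambda)$ is a multiple of $\varphi_R(\lambda,\cdot)$. Closing the diagram with a cup and a cap shows that its value at $\emptyset$ is $d_\lambda/D_R$. Finally $\varphi_R(\lambda,\emptyset)=Z_*c_0\cdots c_{k-1}/\Delta(\emptyset)=1$.
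\end{proof}

For $k=1$ we have $\varphi_R=\varphi$ and $D_R=D$, and (\ref{orth}) gives
\begin{equation}\label{norm}
\sum_ld_l\,\varphi(j,l)^2=D^2/d_j.
\end{equation}

\section{Preliminaries}

From now on $q=e^{\pi\ii/r}$ with $r=N+a$, so that $s(u)=2\sin\frac{\pi u}{r}$. Until Section \ref{pf}, $a$ ranges over a compact subset of $\mathbb C\smallsetminus\frac12\mathbb Z$, and all estimates are uniform in $a$.

\subsection{The Lobachevsky function and the quantum dilogarithm}

Let $\Lambda(\theta)=-\int_0^\theta\log|2\sin t|\,dt$, so that $v_8=8\Lambda(\frac\pi4)$. For real $u$, let $L(u)=-\Lambda(\pi u)/\pi$. The restriction of $L$ to $(0,1)$ extends holomorphically to $\mathbb C\smallsetminus((-\infty,0]\cup[1,\infty))$, with at most quadratic growth. The extension satisfies $L'(u)=\log(2\sin\pi u)$ and $L(1-u)=-L(u)$. For $z/r$ in a compact subset of the strip $0<\re u<1$ and $N$ large, let
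$$g(z)=r\int_{-\infty}^\infty L\Big(\frac{z+\ii\,y}{r}\Big)\frac{\pi\,dy}{2\cosh^2\pi y}.$$
This is a form of the logarithm of Faddeev's quantum dilogarithm.

\begin{lemma}\label{qd}
\begin{enumerate}
\item[(1)] The function $g$ is holomorphic, and $e^{g(z+\frac12)-g(z-\frac12)}=s(z)$.
\item[(2)] For bounded $c$, we have $g(ru+c)=rL(u)+cL'(u)+O(1/N)$.
\item[(3)] Let $c\in\{1,n-1,a,n-a\}$. For integers $j$ with $j/N$ in a compact subinterval of $(0,1)$,
$$\prod_{i=0}^{j-1}\frac1{s(i+c)}=\kappa_c\,e^{-g(j+c-\frac12)},\qquad \kappa_c=\frac{\Gamma(c)}{\sqrt{2\pi}}\Big(\frac{2\pi}r\Big)^{c-\frac12}\big(1+O(1/N)\big),$$
where $\kappa_c$ does not depend on $j$.
\item[(4)] For $0\leqslant j\leqslant N$ and $|u|\leqslant 2N$ with $\im u$ bounded,
$$\log\prod_{i=0}^{j-1}|s(i+u)|\leqslant N\Big(L\Big(\frac{j+\re u}N\Big)-L\Big(\frac{\re u}N\Big)\Big)+O(\log N),$$
with equality if $u\in\{1,n-1,a,n-a\}$.
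\end{enumerate}
\end{lemma}

\begin{proof}
For (1), apply the residue theorem to $rL(w/r)\pi/\sin^2\pi(w-z)$ on the strip $|\re(w-z)|\leqslant\frac12$. Part (2) follows from Taylor's formula, since the kernel is even, has mass $1$ and decays exponentially.

In (3), $\kappa_c$ is independent of $j$ by (1). To compute it, write $s(y)=\frac{2\pi y}{r}\cdot\frac{\sin(\pi y/r)}{\pi y/r}$. The product of the first factors is $(2\pi/r)^j\Gamma(j+c)/\Gamma(c)$. Apply Stirling's formula to it, apply the midpoint rule to the logarithms of the second factors, and compare with (2).

For (4), let $y=i+u$ and let $\rho$ be the distance from $\re y$ to $N\mathbb Z$. If $\rho$ exceeds a large constant, then $\log|s(y)|=\log|2\sin(\pi\re y/N)|+O(1/\rho)$. These errors sum to $O(\log N)$, and so does the error in replacing the sum by an integral. The boundedly many other factors are bounded above. For the four listed values of $u$ they are also bounded below by a multiple of $1/N$, because $2a\notin\mathbb Z$ and $i<N$.
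\end{proof}

\subsection{Truncated hyperideal tetrahedra and the potential function}

Let
$$V(\xi,\xi',t)=\sum_{y\in\{\xi,-\xi,\xi',-\xi'\}}L\Big(t+\frac12+y\Big)-4L(t).$$
Near $(0,0,\frac14)$ this function is holomorphic, and it is even in $\xi$ and in $\xi'$. At that point its gradient vanishes and its Hessian is $\mathrm{diag}(-2\pi,-2\pi,-8\pi)$.

\begin{lemma}\label{max}
On $[-\frac12,\frac12]^2\times[0,1]$ we have $V\leqslant v_8/\pi$, with equality only at $(0,0,\frac14)$.
\end{lemma}

\begin{proof}
The function $\pi V$ is the sum of
$$\Lambda(\pi t)+\Lambda(\pi t)+\Lambda\big(-\pi(t+\tfrac12+\xi)\big)+\Lambda\big(-\pi(t+\tfrac12-\xi)\big)$$
and of the same expression in $\xi'$. Reduce the four angles to $[0,\pi)$. Their sum is a multiple of $\pi$. If one of them is not in $(0,\frac\pi2)$, the expression is at most $3\Lambda(\frac\pi6)<4\Lambda(\frac\pi4)$. Otherwise their sum is $\pi$. Since $\Lambda$ is strictly concave on $(0,\frac\pi2)$, the expression is then at most $4\Lambda(\frac\pi4)$, with equality only if all four angles are $\frac\pi4$.
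\end{proof}

For small $\xi,\xi'>0$, let $\mathcal T(\xi,\xi')$ be the truncated hyperideal tetrahedron \cite{BB} with dihedral angles $2\pi\xi$ and $2\pi\xi'$ at two opposite edges. The other four edges have angle $0$ and are shrunk to ideal points. As $\xi,\xi'\to0$, it tends to the regular ideal octahedron. Let $t(\xi,\xi')$ be the solution of $\partial_tV=0$ near $\frac14$.

\begin{lemma}\label{length}
The length $\ell$ of the edge with angle $2\pi\xi$ is $-\partial_\xi V(\xi,\xi',t(\xi,\xi'))$.
\end{lemma}

\begin{proof}
The Cosine Law (see \cite[Section 3.2]{Y}) gives
$$\cosh\ell=\frac{2+(1-\cos2\pi\xi)\cos2\pi\xi'}{1+\cos2\pi\xi},\qquad\text{that is,}\qquad \tanh^2\frac\ell2=\frac{\sin^2\pi\xi\,\cos^2\pi\xi'}{1-\sin^2\pi\xi\,\sin^2\pi\xi'}.$$
The equation $\partial_tV=0$ reads $(\cos^2\pi\xi-\sin^2\pi t)(\cos^2\pi\xi'-\sin^2\pi t)=\sin^4\pi t$, which gives
$$\tan^2\pi t=\frac{\cos^2\pi\xi\,\cos^2\pi\xi'}{1-\sin^2\pi\xi\,\sin^2\pi\xi'}.$$
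So $\tanh\frac\ell2=\tan\pi t\tan\pi\xi$, and $\partial_\xi V=\log\frac{\cos\pi(t+\xi)}{\cos\pi(t-\xi)}=-\ell$.
\end{proof}

\subsection{Hyperbolic Dehn filling}\label{dehn}

We recall the results of Thurston \cite{Th}, Neumann-Zagier \cite{NZ} and Yoshida \cite{Yo}. Let $M$ be an oriented cusped hyperbolic $3$-manifold. Choose some of its cusps, indexed by $v$, with positively oriented bases $(\lambda_v,\mu_v)$, and keep the other cusps complete. The nearby hyperbolic structures are parametrized by the logarithmic holonomies $u_v$ of the $\lambda_v$. The logarithmic holonomy $w_v$ of $\mu_v$ is holomorphic in $\mathbf u=(u_v)$, and $w_v/u_v$ tends to a point of the upper half plane as $\mathbf u\to0$. There is a holomorphic function $\Psi$ with $\Psi(0)=0$ and $\partial\Psi/\partial u_v=2w_v$.

If all $|b_v|$ are large, the equations $b_vu_v+w_v=2\pi\ii$ have a unique small solution. The filling $M_{\mathbf b}$ along the slopes $b_v\lambda_v+\mu_v$ is then hyperbolic, and at this solution
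\begin{equation}\label{NZ}
(\Vol+\ii\,\CS)(M_{\mathbf b})\equiv(\Vol+\ii\,\CS)(M)+\frac{\Psi-\sum_vu_vw_v}{4\ii}-\frac\pi2\sum_vu_v\pmod{\ii\,\pi^2}.
\end{equation}
The sign of $\CS$ depends on the orientation. We orient $S^3$ so that filling a circle around two strands along $b\lambda+\mu$ inserts $\Theta^b$, where $\lambda$ is the longitude and $\mu$ the meridian of the circle.

\section{Computation of the invariants}

For a pair $(N,n)$ and a polynomial $P$ in variables $X_v$ indexed by the vertices of $T$, let
\begin{equation}\label{bracket}
\langle P\rangle=D^{-m}\sum_{0\leqslant l_v\leqslant N}P\big((X_{l_v})_v\big)\prod_vd_{l_v}\theta_{l_v}^{b_v}\prod_{e=vw}\varphi(l_v,l_w),
\end{equation}
where $e$ runs over the edges of $T$. Suppose that $K=K(T,\mathbf b)$ is a knot.

\begin{proposition}\label{tree}
We have
$$J_N^{n,k}(K;q)=D_R^{-m}\sum_{\mu_v\subset(N^k)}\prod_vd_{\mu_v}\theta_{\mu_v}^{b_v}\prod_{e=vw}\varphi_R(\mu_v,\mu_w).$$
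In particular, $J_N^{n,1}(K;q)=\langle1\rangle$.
\end{proposition}

\begin{proof}
By (\ref{tangle}) and Proposition \ref{racah}, the eigenvalue of $A_v$ on $W_\nu$ is
$$A_v(\nu)=\theta_\nu^{b_v}\prod_w\sum_\mu \frac{d_\mu}{D_R}\,\varphi_R(\mu,\nu)A_w(\mu),$$
where $w$ runs over the children of $v$. The invariant is $D_R^{-1}\sum_\nu d_\nu A_{\mathrm{root}}(\nu)$.
\end{proof}

\begin{proposition}\label{det}
Let $T$ be a path with consecutive vertices $1,\dots,m$. Then, with the right hand side computed for $(N',n')$,
$$J_N^{n,k}(K;q)=Z_*^{-1}\,\theta_*^{-\sum_vb_v}\det\big[\langle X_1^iX_m^j\rangle\big]_{0\leqslant i,j<k}.$$
\end{proposition}

\begin{proof}
By (\ref{dim}), the Cauchy-Binet formula and (\ref{norm}),
$$D_R^2=\sum_\mu d_\mu=\frac{\det\big[\sum_ld_lX_l^{i+j}\big]_{0\leqslant i,j<k}}{\Delta(\emptyset)^2d_*}=\frac1{\Delta(\emptyset)^2d_*}\prod_{j<k}\frac{D^2}{d_jc_j^2}=\Big(\frac{D^kZ_*}{\Delta(\emptyset)^2d_*}\Big)^2.$$
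Substitute this, (\ref{dim}) and the formula for $\varphi_R$ into Proposition \ref{tree}. No sign appears, since $m$ is even. The factors $\Delta(\mu_v)$ cancel at the interior vertices, and one Vandermonde determinant remains at each end. The Cauchy-Binet formula, applied at each vertex, gives the result.
\end{proof}

We now expand each $\varphi$ in (\ref{bracket}) by (\ref{phi}), with an index $j_e$ for the edge $e$. Put
$$x_v=l_v+h,\qquad \xi_v=\frac{x_v}r-\frac12,\qquad t_e=\frac{j_e}r,\qquad \mathbf z=\big((\xi_v)_v,(t_e)_e\big)\in\mathbb C^{2m-1},$$
$$U(\mathbf z)=\sum_{e=vw}V(\xi_v,\xi_w,t_e).$$
Let $\mathbf z_0$ be the point with all $\xi_v=0$ and all $t_e=\frac14$, and let $U_0=U(\mathbf z_0)=(m-1)v_8/\pi$. The Hessian of $U$ at $\mathbf z_0$ is diagonal, with entries $-2\pi\val(v)$ and $-8\pi$, where $\val(v)$ is the valence. We fix $\delta\in(0,\frac1{100})$ such that the real part of the Hessian of $U$ is negative definite on the closure of
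$$\mathbb D=\big\{\mathbf z:\ |\re(\mathbf z-\mathbf z_0)|_\infty<2\delta,\ |\im\mathbf z|_\infty<2\delta\big\}.$$
By Lemma \ref{max} there is an $\epsilon_0>0$ such that
\begin{equation}\label{gap}
U(\mathbf z)\leqslant U_0-\epsilon_0\quad\text{for real $\mathbf z$ with $|\xi_v|\leqslant\tfrac12$, $0\leqslant t_e\leqslant1$ and $|\mathbf z-\mathbf z_0|_\infty\geqslant\tfrac\delta2$}.
\end{equation}
Both $\delta$ and $\epsilon_0$ depend only on $T$. Note that $X_{l_v}=-2\cos2\pi\xi_v$ is an even function of $\xi_v$.

\begin{proposition}\label{summand}
The terms of $\langle P\rangle$ with $\mathbf z\in\mathbb D$ are the values of $P\cdot F_N$, where $F_N$ is holomorphic on $\mathbb D$ and odd in each $\xi_v$. Uniformly on $\mathbb D$,
$$F_N(\mathbf z)=C_N\big(A(\mathbf z)+O(1/N)\big)\,e^{r\left(U(\mathbf z)+2\pi\ii\sum_vb_v\xi_v^2\right)},$$
where
$$C_N=\frac{\big(\Gamma(a)\Gamma(n-a)\big)^{m-1}}{\prod_{i=1}^{n-1}(a-i)^m}\;r^{2n-2-m}\,e^{-\frac{\pi\ii}2r\sum_vb_v}.$$
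The function $A$ is independent of $N$ and $a$, and it is $\prod_v\sin2\pi\xi_v$ times a holomorphic function without zeros.
\end{proposition}

\begin{proof}
Since $N=r-a$, we have
\begin{equation}\label{Z}
Z_j=\prod_{i=0}^{j-1}s(i+1)s(i+n-1)s(i+a)s(i+n-a).
\end{equation}
Also $X_l-X_i=-s(i+h+x)s(i+h+r-x)$ for $x=l+h$. By Lemma \ref{qd} (1) and (3), the factor of the edge $e=vw$ is
$$\prod_{y\in\{x_v,\,r-x_v,\,x_w,\,r-x_w\}}e^{g(j_e+h-\frac12+y)-g(h-\frac12+y)}\prod_{c\in\{1,\,n-1,\,a,\,n-a\}}\kappa_c\,e^{-g(j_e+c-\frac12)}.$$
It is holomorphic on $\mathbb D$, and even in $\xi_v$ and in $\xi_w$. The four numbers $c-\frac12$ add up to $2n-2$, and $L(\frac12+\xi)+L(\frac12-\xi)=0$. So by Lemma \ref{qd} (2) and (3), this factor is
$$\Gamma(a)\Gamma(n-a)\,r^{2-2n}\big(A_e(\mathbf z)+O(1/N)\big)e^{rV(\xi_v,\xi_w,t_e)},$$
where $A_e$ has no zeros and does not depend on $a$.

At a vertex, $d_l$ is a constant times $s(2x)\prod_cs(x+c)^2$, where $c$ runs over $1-h,2-h,\dots,h-1$. This is odd under $x\mapsto r-x$, and it equals a nonzero constant times
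$$r^{2n-3}\big(\sin2\pi\xi\,\cos^{2n-4}\pi\xi+O(1/N)\big).$$
Next, $x^2/r=r\xi^2+x-r/4$ and $x\in h+\mathbb Z$. Hence
$$\theta_l^b=(-1)^{b(n-1)}\,e^{-2\pi\ii\,bh^2/r}\,e^{-\frac{\pi\ii}2rb}\,e^{2\pi\ii\,rb\xi^2},$$
and we use the right hand side, which is even in $\xi$, as the extension of $\theta_l^b$. Finally,
$$D=\prod_{i=1}^{n-1}\frac{s(a-i)}{s(i)}=\big(1+O(1/N)\big)\prod_{i=1}^{n-1}\frac{a-i}i.$$
Multiplying these factors gives the result.
\end{proof}

We use the Poisson Summation Formula in its contour form, one variable at a time. Choose $\delta'\in[\delta,\delta+\frac1N]$ so that the lines $\re\xi=\pm\delta'$ and $\re t=\frac14\pm\delta'$ have distance at least $\frac1{20N}$ from the points $\xi=x/r-\frac12$ with $x\in h+\mathbb Z$, and $t=j/r$ with $j\in\mathbb Z$, respectively. For either variable, let $I(y)$ be the horizontal segment at height $y$ between the two lines, oriented to the right. Let $S(y)$ be the part of the two lines where the imaginary part is at most $y$ in absolute value.

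\begin{proposition}\label{Poisson}
Fix $\eta\in(0,\delta)$ and $\tau\in(-\eta,\eta)$. Let $f$ be holomorphic near the rectangle bounded by $I(\pm\eta)$ and $S(\eta)$, and let $\sum f$ be the sum over the lattice points between the two lines. For large $N$ the following hold, with kernels $O(\cdot)$ that do not depend on $f$.
\begin{enumerate}
\item[(1)] If $f(\xi)$ is odd, then
$$\sum f=2\ii\,(-1)^{N+n}\,r\sin\pi a\int_{I(-\eta)}f\,e^{-2\pi\ii\,r\xi}\big(1+O(e^{-2\pi\eta N})\big)d\xi+\int_{S(\eta)}f\cdot O(N)\,d\xi.$$
\item[(2)] For any $f(t)$,
$$\sum f=r\int_{I(\tau)}f\,dt+\int_{I(\eta)\cup I(-\eta)}f\cdot O(Ne^{-2\pi\eta N})\,dt+\int_{S(\eta)}f\cdot O(N)\,dt.$$
\end{enumerate}
\end{proposition}

\begin{proof}
In (1), $\sum f$ is the integral of $rf/(e^{2\pi\ii(x-h)}-1)$ around the rectangle, where $x=r(\xi+\frac12)$. The denominator is bounded away from $0$ on $S(\eta)$. The two horizontal sides contribute
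\begin{equation}\label{sides}
r\int_{I(-\eta)}\frac{f\,d\xi}{e^{2\pi\ii(x-h)}-1}+r\int_{I(\eta)}\frac{f\,d\xi}{e^{-2\pi\ii(x-h)}-1}+r\int_{I(\eta)}f\,d\xi.
\end{equation}
The last term is the zeroth Fourier coefficient. We move it to $I(0)$ at the cost of an integral over $S(\eta)$, and there it vanishes because $f$ is odd. In the second term we substitute $-\xi$ for $\xi$. Since $2h\in\mathbb Z$, the kernel on $I(-\eta)$ becomes
$$\frac1{e^{2\pi\ii(x-h)}-1}-\frac1{e^{2\pi\ii(x-h-a)}-1}=(1-e^{2\pi\ii a})\,e^{-2\pi\ii(x-h)}\big(1+O(e^{-2\pi\eta N})\big).$$
As $e^{-2\pi\ii(x-h)}=(-1)^{N+n-1}e^{-\pi\ii a}e^{-2\pi\ii\,r\xi}$, this proves (1). For (2), use (\ref{sides}) with $rt$ in place of $x-h$, and move the last integral to $I(\tau)$.
\end{proof}

\section{Asymptotics}

By Propositions \ref{summand} and \ref{Poisson}, the exponent of the leading Fourier coefficient is
$$\Phi(\mathbf z)=U(\mathbf z)+2\pi\ii\sum_v(b_v\xi_v^2-\xi_v).$$
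In this section all $|b_v|\geqslant B$, and $B$ is increased finitely many times, depending only on $T$.

\subsection{Critical points and critical values of $\Phi$}\label{cv}

\begin{proposition}\label{crit}
For large $B$, the function $\Phi$ has a critical point $\mathbf z^*=(\boldsymbol\xi^*,\mathbf t^*)$ that tends to $\mathbf z_0$ as $B\to\infty$. It satisfies $\xi_v^*=O(1/|b_v|)$ and $0<-\im\xi_v^*=O(1/b_v^2)$, with constants depending only on $T$. In particular, $\Phi(\mathbf z^*)\to U_0$ as $B\to\infty$.
\end{proposition}

\begin{proof}
Since $U$ is even in $\xi_v$, we can write $\partial U/\partial\xi_v=\xi_v\alpha_v(\mathbf z)$, where $\alpha_v$ is holomorphic and $\alpha_v(\mathbf z_0)=-2\pi\val(v)$. The critical point equations are
$$t_e=t(\xi_v,\xi_w),\qquad \xi_v=\Big(2b_v-\frac{\ii}{2\pi}\alpha_v(\mathbf z)\Big)^{-1}.$$
The implicit function theorem, with the $1/b_v$ as parameters, gives a solution near $\mathbf z_0$. The second equation gives $\im\xi_v^*=|\xi_v^*|^2\re\alpha_v(\mathbf z^*)/2\pi$, and the estimates follow.
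\end{proof}

\begin{proposition}\label{volume}
For large $B$, the knot $K$ is hyperbolic, and
$$\zeta=2\pi\Phi(\mathbf z^*)-\ii\,\pi^2\sum_vb_v$$
has real part $\Vol(S^3\smallsetminus K)$ and imaginary part congruent to $\CS(S^3\smallsetminus K)$ modulo $\pi^2/2$.
\end{proposition}

\begin{proof}
The link $K(T,\mathbf 0)$ lies in the projection sphere $\Sigma$. For each $v$, add a circle $C_v$, perpendicular to $\Sigma$, around the two strands where $\Theta^{b_v}$ is inserted. Let $M$ be the complement of the resulting link. Then $S^3\smallsetminus K=M_{\mathbf b}$. We decompose $M$ into the blocks of Costantino-Thurston \cite{CT}.

The tangles of the children of $v$ cut the band of $v$ into $\val(v)$ segments. The two regions of $\Sigma$ at the sides of the band run along all of these segments. So each segment is crossed by a disk that spans $C_v$ and meets $K(T,\mathbf 0)$ twice. We choose these disks symmetric in $\Sigma$ and with disjoint interiors.

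Let $e=vw$ be an edge, with $w$ a child of $v$. The two disks of $v$ next to the tangle of $w$ form a sphere, and so do the two outermost disks of $w$. At a vertex of valence one, we use the two sides of its single disk. The shell between the two spheres contains four radial strands, which $C_v$ and $C_w$ divide into pairs in the two different planar ways. These $m-1$ shells fill $S^3$.

The half of a shell above $\Sigma$ is combinatorially a truncated tetrahedron. Its truncation triangles are the four half-disks, and its faces lie in $\Sigma$. Its edges are the four strands and two opposite edges that come from $C_v$ and $C_w$.

For small $\xi_v>0$, give this tetrahedron the shape $\mathcal T(\xi_v,\xi_w)$, and give its mirror image the same shape. Every half-disk of $v$ becomes a triangle with angles $(2\pi\xi_v,0,0)$. So the pieces glue by isometries to a hyperbolic structure on $M$. The cusps along $K(T,\mathbf 0)$ are complete, because their cross sections are cycles of Euclidean rectangles glued along opposite sides, then doubled. The longitude $\lambda_v$ of $C_v$ has holonomy a rotation by $4\pi\xi_v$. The meridian $\mu_v$ lies in $\Sigma$, and its holonomy is a translation by the sum of the lengths of the edges that come from $C_v$.

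As $\boldsymbol\xi\to0$, these structures tend to a complete one made of $2(m-1)$ regular ideal octahedra. Thus $M$ is hyperbolic and $\Vol(M)=2\pi U_0$. Since the reflection in $\Sigma$ reverses the orientation, $\CS(M)\equiv0$ modulo $\pi^2/2$.

Let $W(\boldsymbol\xi)$ be the value of $U$ at $t_e=t(\xi_v,\xi_w)$. In the notation of Section \ref{dehn}, Lemma \ref{length} gives
$$u_v=4\pi\ii\,\xi_v,\qquad w_v=\partial W/\partial\xi_v,$$
where the sign is fixed by $\im(w_v/u_v)>0$. Both sides of the second identity are holomorphic, so it holds for all small complex $\boldsymbol\xi$. Hence $\Psi=8\pi\ii\,(W-U_0)$. The filling equations $b_vu_v+w_v=2\pi\ii$ are then the critical point equations of $\Phi$. At their solution,
$$\frac{\Psi-\sum_vu_vw_v}{4\ii}-\frac\pi2\sum_vu_v=2\pi(W-U_0)+4\pi^2\ii\sum_v\big(b_v\xi_v^{*2}-\xi_v^*\big)=2\pi\big(\Phi(\mathbf z^*)-U_0\big).$$
The result follows from (\ref{NZ}).
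\end{proof}

\subsection{Asymptotics of the leading Fourier coefficient}\label{leading}

Since $U$ is real at real points, there is a constant $C$, depending only on $T$, with
\begin{equation}\label{quad}
\re U(\mathbf z)\leqslant U(\re\mathbf z)+C|\im\mathbf z|_\infty^2\qquad\text{on }\mathbb D.
\end{equation}
Fix $\eta\in(0,\delta)$ so small that $C\eta^2\leqslant\epsilon_1$, where $\epsilon_1=\frac12\min\{\epsilon_0,2\pi\eta\}$. Take $B$ so large that $|\mathbf z^*-\mathbf z_0|_\infty<\eta/2$.

We apply Proposition \ref{Poisson} (1) to each $\xi_v$, with the height $\eta_v=-\im\xi_v^*$ in place of $\eta$. We apply Proposition \ref{Poisson} (2) to each $t_e$, with the height $\eta$ and with $\tau=\im t_e^*$. Let $\langle P\rangle_0$ be the term obtained by choosing the first integral for every variable. Its domain is the horizontal box
$$\mathbb B=\{\mathbf z:\ \im\mathbf z=\im\mathbf z^*,\ |\re(\mathbf z-\mathbf z_0)|_\infty\leqslant\delta'\},$$
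which contains $\mathbf z^*$ in its interior.

Label two of the vertices $1$ and $m$; if $T$ is a path, take its two ends. Let $X_v^*=-2\cos2\pi\xi_v^*$ and
$$P_{ij}=(X_1-X_1^*)^i(X_m-X_m^*)^j.$$
Let $H$ be the Hessian of $\Phi$ at $\mathbf z^*$. Its real part is negative definite, so $H$ is invertible and the integral of $e^{\mathbf y^TH\mathbf y/2}$ over $\mathbb R^{2m-1}$ is nonzero. Let $\mathbb E$ be the integration against this Gaussian, normalized by $\mathbb E[1]=1$. Put $Y_v=4\pi\sin(2\pi\xi_v^*)\,y_v$, where $y_v$ is the coordinate corresponding to $\xi_v$.

\begin{proposition}\label{lead}
There is an $\omega_n\neq0$, independent of $a$, $i$ and $j$, such that
$$\langle P_{ij}\rangle_0=\frac{\omega_n}{\Gamma(a)\Gamma(n-a)}\;r^{2n-\frac52-\frac{i+j}2}\,e^{\frac{r\zeta}{2\pi}}\Big(\mathbb E\big[Y_1^iY_m^j\big]+o(1)\Big).$$
\end{proposition}

\begin{proof}
The signs in Proposition \ref{Poisson} (1) multiply to $1$, because $m$ is even. So
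$$\langle P_{ij}\rangle_0=(2\ii\sin\pi a)^m\,r^{2m-1}\,C_N\int_{\mathbb B}P_{ij}\,\big(A+O(1/N)\big)e^{r\Phi}\,d\mathbf z.$$
On $\mathbb B$, the real part of $\Phi-U$ is an affine function of $\re\mathbf z$. Hence $\re\Phi$ is strictly concave on $\mathbb B$. As $\mathbf z^*$ is critical, $\re\Phi(\mathbf z)\leqslant\re\Phi(\mathbf z^*)-c|\mathbf z-\mathbf z^*|^2$ on $\mathbb B$ for some $c>0$.

Substitute $\mathbf z=\mathbf z^*+\mathbf y/\sqrt N$. By dominated convergence, the integral equals
$$r^{-\frac{2m-1}2-\frac{i+j}2}\,e^{r\Phi(\mathbf z^*)}\Big(A(\mathbf z^*)\int Y_1^iY_m^j\,e^{\mathbf y^TH\mathbf y/2}d\mathbf y+o(1)\Big).$$
Here $A(\mathbf z^*)\neq0$, since every $\xi_v^*$ is small and nonzero. The reflection formula for $\Gamma$ gives
$$\frac{\sin\pi a}{\prod_{i=1}^{n-1}(a-i)}=\frac{(-1)^{n-1}\pi}{\Gamma(a)\Gamma(n-a)}.$$
The result follows on inserting the value of $C_N$.
\end{proof}

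\subsection{Estimate of the other Fourier coefficients and of the error term}\label{other}

\begin{proposition}\label{rest}
For large $B$ and every fixed $P$, there is an $\epsilon>0$ such that
$$\langle P\rangle-\langle P\rangle_0=O\big(e^{N(\re\Phi(\mathbf z^*)-\epsilon)}\big).$$
\end{proposition}

\begin{proof}
First consider the terms of $\langle P\rangle$ with $|\re(\mathbf z-\mathbf z_0)|_\infty>\delta'$. There are polynomially many of them. The factors $D^{-1}$, $P$ and $\theta_l^b$ are bounded, and $d_l$ is polynomially bounded. Apply Lemma \ref{qd} (4) to (\ref{Z}) and to the products of $X_l-X_i=s(i+h-x)s(i+h+x)$. It shows that each term is at most $N^{O(1)}e^{NU}$, where $U$ is evaluated at the real point $\xi_v=l_v/N-\frac12$, $t_e=j_e/N$. By (\ref{gap}), the sum of these terms is at most $N^{O(1)}e^{N(U_0-\epsilon_0)}$.

Next consider the integrals other than $\langle P\rangle_0$ that come from Proposition \ref{Poisson}. On their domains $|\im\xi_v|\leqslant\eta_v$ and $|\im\mathbf z|_\infty\leqslant\eta$. By Proposition \ref{crit},
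$$\re\Big(2\pi\ii\sum_vb_v\xi_v^2\Big)\leqslant8\pi\delta\sum_v|b_v|\eta_v=O(1/B),$$
with a constant depending only on $T$. All the kernels are $O(N)$.

In each of these integrals, one of two things happens. Either some variable lies on a vertical side, and then $U(\re\mathbf z)\leqslant U_0-\epsilon_0$ by (\ref{gap}). Or some $t_e$ lies on $I(\pm\eta)$, and then its kernel is $O(Ne^{-2\pi\eta N})$, while $U(\re\mathbf z)\leqslant U_0$. By (\ref{quad}) and the choice of $\eta$, in both cases the integral is at most
$$N^{O(1)}e^{N(U_0-\epsilon_1+O(1/B))}.$$
The numbers $\epsilon_0$ and $\epsilon_1$ depend only on $T$, and $\re\Phi(\mathbf z^*)\to U_0$ as $B\to\infty$. This proves the estimate for large $B$.
\end{proof}

\subsection{Proofs of Theorems \ref{main} and \ref{main2}}\label{pf}

By Proposition \ref{rest}, the formula of Proposition \ref{lead} holds for $\langle P_{ij}\rangle$ itself.

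\begin{proof}[Proof of Theorem \ref{main}]
The statements about $\zeta$ are Proposition \ref{volume}. By Proposition \ref{tree} and the case $i=j=0$ of Proposition \ref{lead}, the stated limit holds uniformly on compact subsets of $\mathbb C\smallsetminus\frac12\mathbb Z$.

Let $a_0\in\frac12\mathbb Z$. Since $J_N^{n,1}$ is a Laurent polynomial in $q$, for large $N$ the expression under the limit is holomorphic in $a$ on the disk $|a-a_0|\leqslant\frac14$. The right hand side is entire, and the convergence is uniform on the boundary of the disk. By the maximum principle, it is uniform on the whole disk.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
As before, it suffices to take $2a\notin\mathbb Z$. We use Proposition \ref{det}, and apply the results above to $(N',n')$ and $a'=a-k+1$, so that $r=N'+a'$. Row and column operations show that $\det[\langle X_1^iX_m^j\rangle]=\det[\langle P_{ij}\rangle]$. By Proposition \ref{lead}, this determinant is
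\begin{equation}\label{detasy}
\Big(\frac{\omega_{n'}}{\Gamma(a')\Gamma(n'-a')}\Big)^k\,r^{k(2n'-\frac52)-\frac{k(k-1)}2}\,e^{\frac{kr\zeta}{2\pi}}\Big(\det\big[\mathbb E[Y_1^iY_m^j]\big]_{0\leqslant i,j<k}+o(1)\Big).
\end{equation}

Let $\sigma=\mathbb E[Y_1Y_m]$. Define monic polynomials $\mathsf H_{v,i}$ by $\sum_i\mathsf H_{v,i}(Y)\frac{x^i}{i!}=e^{xY-x^2\mathbb E[Y_v^2]/2}$. The Gaussian integral gives $\mathbb E[\mathsf H_{1,i}(Y_1)\mathsf H_{m,j}(Y_m)]=\delta_{ij}\,j!\,\sigma^j$. So the determinant in (\ref{detasy}) equals $\prod_{j<k}j!\,\sigma^j$.

We claim that $\sigma\neq0$. It is a nonzero multiple of the entry of $H^{-1}$ at $(\xi_1,\xi_m)$. Order the variables as $\xi_1,t_{12},\xi_2,t_{23},\dots,\xi_m$. Then $H$ is tridiagonal, because $\partial_\xi\partial_{\xi'}V=0$. Its entries next to the diagonal are
$$\pi\tan\pi(t_e^*-\xi_v^*)-\pi\tan\pi(t_e^*+\xi_v^*),$$
and they are nonzero because $\xi_v^*$ is small and nonzero. The corner entry of $H^{-1}$ is, up to sign, the product of the entries just above the diagonal divided by $\det H$. This proves the claim.

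Finally $\theta_*\to1$, and by (\ref{Z}),
$$Z_*=\big(1+o(1)\big)\Big(\frac{2\pi}r\Big)^{2k(k-1)}\prod_{j=0}^{k-1}j!\,\frac{\Gamma(n'-1+j)}{\Gamma(n'-1)}\cdot\frac{\Gamma(a'+j)\Gamma(n'-a'+j)}{\Gamma(a')\Gamma(n'-a')}.$$
Divide (\ref{detasy}) by $Z_*$. The factors that depend on $a$ combine to
$$\prod_{j=0}^{k-1}\frac1{\Gamma(a'+j)\Gamma(n'-a'+j)}=\prod_{i=0}^{k-1}\frac1{\Gamma(a-i)\Gamma(n-a-i)},$$
and the exponent of $r$ is $k(2n'-\frac52)+\frac32k(k-1)=2kn-\frac52k^2$. This completes the proof.
\end{proof}

\end{document}
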